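\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bn}{\mathbf{n}}
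\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Nilpotent polynomial averages converge almost everywhere]{Nilpotent
averages along polynomials of distinct degrees converge almost everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Furstenberg--Bergelson--Leibman conjecture for the averages
$\frac1N\sum_{n\le N}\prod_i f_i(T_i^{p_i(n)}x)$ when the polynomials have
distinct degrees. If the transformations $T_i$ generate a nilpotent group of
any step, these averages converge almost everywhere for all bounded
functions, and for totally ergodic transformations the limit is the product
of the integrals. We reduce the problem to an inverse theorem with polynomial
bounds, which we prove in a relative form that allows induction on the number
of transformations.
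\end{abstract}
\maketitle

\section{Introduction}

\subsection{The pointwise question}

Frantzikinakis and Kra \cite{FK} showed that multiple averages of a totally
ergodic transformation along polynomials of distinct degrees converge in the
mean to the product of the integrals, as Bergelson \cite{Ber} had asked. One
would like to know whether this holds almost everywhere, and whether each
polynomial may be given its own transformation. The conjecture of
Furstenberg, Bergelson and Leibman \cite[Section 5.5]{BL} predicts that
polynomial multiple averages converge almost everywhere whenever the
transformations generate a nilpotent group. We confirm this for polynomials
of distinct degrees and identify the limit.

A \emph{nilpotent system} $(X,\cX,\mu,T_1,\ldots,T_k)$ is a probability space
with invertible measure preserving transformations that generate a nilpotent
group. An \emph{integer polynomial} is a polynomial mapping $\bbZ$ into
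$\bbZ$. The \emph{rational Kronecker factor} of $T$ is generated by the sets
that are invariant under some nonzero power of $T$.

\begin{theorem}\label{T:main}
Let $(X,\cX,\mu,T_1,\ldots,T_k)$ be a nilpotent system, let $p_1,\ldots,p_k$
be nonconstant integer polynomials of distinct degrees, and let
$f_1,\ldots,f_k\in L^\infty(\mu)$. Then
$$
A_N(f_1,\ldots,f_k)(x)=\frac1N\sum_{n=1}^N
f_1(T_1^{p_1(n)}x)\cdots f_k(T_k^{p_k(n)}x)
$$
converges for almost every $x$. The limit does not change if each $f_i$ is
replaced by its conditional expectation on the rational Kronecker factor of
$T_i$. In particular, if every $T_i$ is totally ergodic, the limit is
$\prod_i\int f_i\,d\mu$.
\end{theorem}

By H\"older's inequality and Bourgain's maximal inequality \cite{B}, the
theorem extends to $f_i\in L^{q_i}(\mu)$ with $\sum1/q_i<1$. Some algebraic
hypothesis is needed, since for two arbitrary transformations even weak
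convergence can fail \cite{FLW}.

Mean convergence is a case of Walsh's theorem \cite{W}. The mean limit was
identified for commuting transformations in \cite{CFH,FKu}, and for groups of
step two by Koutsogiannis, Kuca and Sun \cite{KKS}. Pointwise convergence is
due to Bourgain \cite{B} for $k=1$, to Krause, Mirek and Tao \cite{KMT} for
the iterates $n,p(n)$ of one transformation, and to Kosz, Mirek, Peluse, Wan
and Wright \cite{KMPWW} for commuting transformations. For noncommuting
transformations the conjecture is known for polynomial averages of a single
function, by Ionescu, Magyar, Mirek and Szarek \cite{IMMS} in step two and by
Song \cite{S} in general (see also the announcement \cite{Ann}). As far as we
know, Theorem~\ref{T:main} is new already for $f_1(T_1^nx)f_2(T_2^{n^2}x)$
when $T_1,T_2$ generate the Heisenberg group. We do not treat polynomials of
equal degree, and unlike \cite{KMPWW} we do not prove variational
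inequalities.

\subsection{Reduction to an inverse theorem}

Number the polynomials so that their degrees satisfy $d_1<\cdots<d_k$. Let
$\fM_l(N,Q)$ be the set of points of $\bbT$ within $QN^{-d_l}$ of a fraction
with denominator at most $Q$. For a function $f_l$ in the $l$-th place of the
average, let $\nu_{f_l}$ be its spectral measure with respect to $T_l$. We
deduce Theorem~\ref{T:main} from the following estimate.

\begin{theorem}\label{T:inverse}
There is a constant $C$, depending only on $p_1,\ldots,p_k$ and the step of
the group, with the following property. If $0<\delta\le1/2$, $N\ge1$, and
$f_0,\ldots,f_k$ are bounded by $1$ with
$|\int f_0\,A_N(f_1,\ldots,f_k)\,d\mu|\ge\delta$, then
$$
\nu_{f_l}\bigl(\fM_l(N,\delta^{-C})\bigr)\ge\delta^C\qquad(1\le l\le k).
$$
\end{theorem}

For the shift on $\bbZ$ this is essentially the inverse theorem of Peluse
\cite{P}, which extends \cite{PP}, and for commuting transformations it is in
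\cite{KMPWW}. Those proofs lower the degree of a Gowers norm by differencing
along one of the $T_l$. In a nilpotent group this changes the problem.

\begin{example}
Suppose that $Z=T_1^{-1}T_2^{-1}T_1T_2$ is central. Then
$T_1^nT_2^h=T_2^h(T_1Z^h)^n$. Differencing along $T_2$ therefore turns the
term $f_1(T_1^nx)$ into several terms with the same iterate $n$ and different
transformations, and the degrees are no longer distinct.
\end{example}

We difference only along central directions. To obtain control in such a
direction, we apply the theorem for $k-1$ terms and regard the omitted term
as an error. The conclusion then inherits structure from each omitted
transformation in turn, and commutators lead to the center. This requires a
version of Theorem~\ref{T:inverse} that is valid modulo an arbitrary family
of errors.

Section~\ref{S:pointwise} derives Theorem~\ref{T:main} from
Theorem~\ref{T:inverse}, following the outline of \cite{KMT,KMPWW} and using
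Bourgain's chaining argument \cite{B}. Section~\ref{S:relative} introduces
the relative theorem. Section~\ref{S:central} reduces it to a Gowers norm
estimate, by a variant of the seminorm smoothing of Frantzikinakis and Kuca
\cite{FKu}. The key step, in Section~\ref{S:join}, combines periodicity along
two noncommuting subgroups. It takes the place of the concatenation theorems
of \cite{TZ,KKL}, and its induction on subgroups is in the spirit of Leibman
\cite{L}. Section~\ref{S:gowers} completes the proof. Dual functions are used
throughout as in \cite{P,PP}.

\section{Reduction to the inverse theorem}\label{S:pointwise}

We write $f^g=f\circ g$, $e(t)=e^{2\pi it}$, and $\bbE$ for averages.
Constants implied by $\lesssim$ may depend on the polynomials, the step and
any fixed parameters.

\begin{proposition}\label{P:red1}
Theorem~\ref{T:main} follows from Theorem~\ref{T:inverse}.
\end{proposition}

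We use two known results. The first follows from \cite[Proposition 4.3]{GT}
by reading off $\theta_k,\theta_{k-1},\ldots$ from the coefficients in turn.
The second is from \cite{IW}, in the form given in \cite[Theorem 2.1]{MSZ}.

\begin{theorem*}{\bf [Weyl]}
Let $0<\eta\le1/2$ and let $I\subset[-N,N]$ be an interval of at least
$\eta N$ integers. If $|\bbE_{n\in I}e(\sum_l\theta_lp_l(n))|\ge\eta$, then
$\theta_l\in\fM_l(N,\eta^{-O(1)})$ for every $l$.
\end{theorem*}

\begin{theorem*}{\bf [Ionescu--Wainger]}
For $\rho>0$ there are finite sets
$\Sigma_1\subset\Sigma_2\subset\cdots\subset\bbQ/\bbZ$ such that $\Sigma_s$
contains all fractions with denominator at most $2^s$ and, for large $s$,
only fractions with denominator at most $\exp(2^{\rho s})$. If $P$ is even,
$\varphi$ is smooth and supported in $[-1,1]$, and
$0<2\eta\le\exp(-2^{\rho s})$, then the multiplier
$\sum_{\theta\in\Sigma_s}\varphi((\xi-\theta)/\eta)$ has norm
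$O_{\rho,P,\varphi}(s)$ on $\ell^P(\bbZ)$.
\end{theorem*}

Since $\fM_l(N,Q)$ has measure $O(Q^3N^{-d_l})$, Weyl's theorem gives
$r_0\ge4$ such that
\begin{equation}\label{E:moment}
\int_{\bbT^k}\Bigl|\bbE_{n\in I}\,e\Bigl(\sum_l\theta_lp_l(n)\Bigr)\Bigr|^{r_0}
d\theta\lesssim N^{-d_1-\cdots-d_k}
\end{equation}
for $I=[1,N]$ and $I=[-N,N]$, and likewise for each single polynomial. In the
rest of this section we assume Theorem~\ref{T:inverse}.

\begin{lemma}\label{L:forms}
For every sufficiently large $P$ there is $c>0$ such that the following hold
for all $N,Q\ge1$.

{\rm(i)} If $\|g_i\|_P\le1$ for $0\le i\le k$, then for every $l\ge1$,
$$
\Bigl|\int g_0A_N(g_1,\ldots,g_k)\,d\mu\Bigr|\lesssim
Q^{-c}+\nu_{g_l}(\fM_l(N,Q))^c .
$$

{\rm(ii)} Let $I\subset\{1,\ldots,k\}$, let $|g_l|\le1$ for $l\in I$, and let
$$
a=\bbE_{n\le N}\,e\Bigl(\sum_{l\notin I}\theta_lp_l(n)\Bigr)
\prod_{l\in I}g_l\circ T_l^{p_l(n)} .
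$$
If $\nu_{g_l}(\fM_l(N,Q))=0$ for some $l\in I$, then
$\|a\|_2^2\lesssim Q^{-c}\sum_{l\in I}\|g_l\|_2^2$.
\end{lemma}

\begin{proof}
(i) Suppose that the integral is at least $\delta$ in modulus, with $\delta$
small. Truncate each $g_i$ at height $K=(2k+2)/\delta$. If $P\ge2k+2$, this
changes the integral by at most $\delta/2$. By Theorem~\ref{T:inverse}, the
truncation of $g_l$ has spectral mass at least $\delta^{C'}$ on
$\fM_l(N,\delta^{-C'})$, with $C'$ independent of $P$. The discarded part has
$L^2$ norm at most $K^{1-P/2}$, which is less than $\delta^{C'/2}/2$ if $P$
is large. So either $\delta^{-C'}>Q$ or
$\nu_{g_l}(\fM_l(N,Q))\ge\delta^{C'}/4$.

(ii) Put $g_0=\ol a$ and $\eta=\sum_{l\in I}\|g_l\|_2^2$, so that
$\|g_0\|_2^2\le\eta$. We superpose $n_0=\lceil1/\eta\rceil$ independent
copies, as in a Poisson suspension. Let the $T_l$ with $l\in I$ act
diagonally on $X^{n_0}$. Adjoin invariant independent variables
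$\zeta_{l,i}$, $l\in I$, $i\le n_0$, uniform on the unit circle, and put
$\zeta_{0,i}=\prod_{l\in I}\ol{\zeta_{l,i}}$. For $l\notin I$ adjoin a circle
coordinate $u_l$, and let $T_l$ rotate it by $\theta_l$ and fix everything
else. Define $G_l=\sum_i\zeta_{l,i}g_l(x_i)$ for $l\in I\cup\{0\}$ and
$G_l=e(u_l)$ otherwise, and multiply $G_0$ by $\prod_{l\notin I}e(-u_l)$.
Rosenthal's inequality gives $\|G_l\|_P\lesssim1$. Integrating out the
$\zeta_{l,i}$ gives $\int G_0A_N(G_1,\ldots,G_k)=n_0\|a\|_2^2$ and
$\nu_{G_l}=n_0\nu_{g_l}$ for $l\in I$. Now apply (i).
\end{proof}

Define $q>2$ by $1/q=1/2-1/r_0$. Fix an even $P\ge4k$ for which the lemma
holds and $\gamma=q(P-2k)/(P-2)$ exceeds $2$, and fix $2<r<\gamma$. Let
$|f_l|\le1$, $\lambda>1$ and $N_j=\lfloor\lambda^j\rfloor$. Let $\varphi$ be
smooth and even, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. When
the index $l$ is understood we write $f,T,p,d$ for $f_l,T_l,p_l,d_l$. Put
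$$
\Pi^{m,j}_\theta f=\sum_{u\in\bbZ}\eta\check\varphi(\eta u)e(-\theta u)\,
f\circ T^u,\qquad \eta=2^mN_j^{-d}.
$$
This operator has multiplier $\varphi((\xi-\theta)/\eta)$, it is uniformly
bounded on $L^\infty$, and
\begin{equation}\label{E:eigen}
\|(\Pi^{m,j}_\theta f)\circ T^u-e(\theta u)\Pi^{m,j}_\theta f\|_\infty
\lesssim|u|\eta .
\end{equation}
Let $B_j(s,m)$ be the average $A_{N_j}$ of the functions
$\sum_{\theta\in\Sigma_s}\Pi^{m,j}_\theta f_l$. Set
$$
m(j)=\lceil C_0\log_2j\rceil,\quad s(m)=\lceil C_1\log_2m\rceil,\quad
\rho=\frac1{2\max(C_0,C_1)},
$$
where $C_0=3/c$ and $C_1$ is a large integer chosen below. For large $m$, the
denominators in $\Sigma_m$ are at most $\Theta=\exp(2^{\rho m})$, and those
in $\Sigma_{s(m)}$ are $2^{o(m)}$. If $m(j)\ge m$, then $N_j$ exceeds any
fixed power of $\Theta$.

\begin{lemma}\label{L:sup}
Let $m$ be large and $s(m-1)\le s_1\le s_2\le m$. Outside a set of measure
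$O(m^{-2})$ we have, for all $j$ with $m(j)\ge m$,

{\rm(a)} $|B_j(s(m-1),m)-B_j(s(m-1),m-1)|\le m^{-2}$,

{\rm(b)} $|B_j(s_2,m)-B_j(s_1,m)|\le m^{-2}$.
\end{lemma}

\begin{proof}[Proof of {\rm(a)}]
The difference is a sum of $2^{o(m)}$ averages. In each, one function is
$(\Pi^{m,j}_\theta-\Pi^{m-1,j}_\theta)f_{l_0}$, and the others are
$\Pi^{m,j}_{\theta_l}f_l$ or $\Pi^{m-1,j}_{\theta_l}f_l$. From each of the
latter we split off $\Pi^{-m,j}_{\theta_l}f_l$. By \eqref{E:eigen}, up to
$O(2^{-m})$ this part contributes $e(\theta_lp_l(n))$ times a bounded
function independent of $n$. We are left with averages as in
Lemma~\ref{L:forms}(ii), with $l_0\in I$. Their functions $g_{l,j}$ are
bounded and have spectrum where
$2^{-m-1}\le N_j^{d_l}|\xi-\theta_l|\le2^m$, so
$\sum_j\|g_{l,j}\|_2^2\lesssim m$. The spectrum of $g_{l_0,j}$ misses
$\fM_{l_0}(N_j,2^{m-3})$. Hence the supremum over $j$ has $L^2$ norm at most
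$2^{o(m)}(2^{-m}+2^{-cm/2})$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
By telescoping it suffices to bound
$\sup_j|A_{N_j}(F_{1,j},\ldots,F_{k,j})|$, where
$F_{l,j}=\sum_\theta\Pi^{m,j}_\theta f_l$. Here $\theta$ runs over
$\Sigma_{s_1}$, $\Sigma_{s_2}$ or $\Sigma_{s_2}\setminus\Sigma_{s_1}$, and
over the last of these for some index $l_0$. We may restrict $j$ to a finite
set. Put $N_0=\lceil\Theta^{4P}\rceil$. In this proof, exponents written
$O(1)$ do not depend on $C_1$.

\smallskip\noindent\emph{Step 1: separating two variables.}
For $0<t\le1$, $n=\lceil tN_j\rceil$ and $u\in\bbZ$, put
$$
v_{l,j}(x)(t,u)=\sum_\theta
\Bigl[e(-\theta p(n))\,\Pi^{m,j}_\theta f(T^{p(n)}x)\Bigr]e(\theta u).
$$
At $u=p(n)$ this equals $F_{l,j}(T^{p(n)}x)$. By \eqref{E:eigen}, each
coefficient in brackets changes by $O(2^m/N_j)$ when $n$ increases by $1$.
Each phase $e(\sum_l\theta_lp_l(n))$ has period $O(\Theta^k)$, and there are
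at most $\Theta^{2k}$ of them. Therefore
\begin{equation}\label{E:factor}
A_{N_j}(F_{1,j},\ldots,F_{k,j})(x)=\int_0^1\bbE_{h\le N_0}\prod_l
v_{l,j}(x)(t,p_l(h))\,dt+O(\Theta^{-1}).
\end{equation}
Also, by \eqref{E:eigen}, $v_j(T^{u_0}x)(t,u)$ and $v_j(x)(t,u+u_0)$ differ
by less than any fixed power of $1/\Theta$ when $|u_0|\le\Theta^{O(1)}$.

\smallskip\noindent\emph{Step 2: size and variation.}
We take norms in $u$ over a period, and put
$\|v\|^2=\int\|v(t,\cdot)\|_2^2\,dt$. Let $V(x)$ be the $r$-variation of
$j\mapsto v_j(x)$ in this norm. We claim that
\begin{equation}\label{E:two}
\|V\|_2\lesssim m^{1/2},\qquad
\sup_{x,j,t}\|v_j(x)(t,\cdot)\|_P\lesssim m .
\end{equation}

For the first bound, compare the coefficient of $e(\theta u)$ with
$\Pi^{0,j}_\theta f(x)$. The difference has a multiplier which is
$O(\min(1,N_j^d|\xi-\theta|))$ and vanishes when $N_j^d|\xi-\theta|>2^m$. So
the square function of these differences, over $j$ and $\theta$, has $L^2$
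norm $O(m^{1/2})$. Next, $\Pi^{0,j}_\theta f=\Pi^{0,j}_\theta f_\theta$,
where the $f_\theta$ are the spectral projections of $f$ to disjoint arcs.
The $r$-variation of ergodic averages is bounded on $L^2$ for $r>2$ \cite{B}.
Applying this to the product of $T$ with a rotation, and using a square
function to pass to smooth weights, we see that the $r$-variation of
$\Pi^{0,j}_\theta f_\theta$ has $L^2$ norm $O(\|f_\theta\|_2)$. We sum over
$\theta$ in $\ell^2$ by Minkowski's inequality.

For the second bound it suffices to treat
$w_0=\sum_{\theta\in\Sigma_s}\Pi^{m,j}_\theta f(x)e(\theta\,\cdot)$ with
$s\le m$. Put
$$
\kappa(u)=\eta\check\varphi(\eta u)(1+\eta^2u^2),\quad
g(u)=\frac{f(T^ux)}{1+\eta^2u^2},\quad
a_\theta=\kappa*(e(-\theta\,\cdot)g),
$$
and $w_u=\sum_\theta a_\theta(u)e(\theta\,\cdot)$. This agrees with $w_0$ at
$u=0$. The sequence $u\mapsto w_u(u)$ is the image of $g$ under the
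Ionescu--Wainger multiplier built from $\varphi-\varphi''/4\pi^2$. Each
$a_\theta$ has spectrum in $[-\eta,\eta]$, and $P\eta<\Theta^{-P}$. Expanding
the $P$-th powers therefore gives
$$
\sum_u\|w_u\|_P^P=\sum_u|w_u(u)|^P\lesssim m^P/\eta .
$$
Finally $w_0=\sum_u2\eta\check\varphi(2\eta u)w_u$, and H\"older's inequality
gives $\|w_0\|_P\lesssim m$.

\smallskip\noindent\emph{Step 3: chaining.}
Define seminorms by
$|w|_u^k=\int\bbE_{h\le N_0}|w(t,u+p(h))|^k\,dt$. By \eqref{E:moment} and the
Hausdorff--Young inequality, averaging along $p(h)$, $h\le N_0$, maps
$\ell^2(\bbZ)$ to $\ell^q(\bbZ)$ with norm $O(N_0^{-d/r_0})$. By the large
sieve inequality, for even exponents up to $P$, norms of our trigonometric
polynomials over intervals of length at least $N_0$ are bounded by a constant
times their norms over a period. Hence, if $J$ is an interval of length at
least $N_0^d$, $\|w\|\le\eps$ and $\sup_t\|w(t,\cdot)\|_P\lesssim m$, then
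$$
\bbE_{u\in J}|w|_u^{kq}\lesssim
\Bigl(\int\|w(t,\cdot)\|_{2k}^{2k}\,dt\Bigr)^{q/2}\lesssim m^{kq}\eps^\gamma,
$$
where we interpolated between $L^2$ and $L^P$.

Suppose that $V(x)\le m^3$. For $\eps\le m^3$, greedy selection gives an
$\eps$-net $\mathcal N_\eps(x)$ in the set $\{v_j(x)\}$ with
$O((m^3/\eps)^r)$ elements. Join each point of $\mathcal N_{\eps'}$ to a
nearest point of $\mathcal N_{2\eps'}$, apply the last estimate to the
differences, and sum over $\eps'=\eps/2,\eps/4,\ldots$. Since $\gamma>r$, we
obtain
\begin{equation}\label{E:chain}
\begin{split}
\bbE_{u\in J}\max_j\min_{w\in\mathcal N_\eps(x)}|v_j(x)-w|_u^{kq}
&\lesssim m^{O(1)}\eps^{\gamma-r},\\
\bbE_{u\in J}\max_j|v_j(x)|_u^{kq}&\lesssim m^{O(1)} .
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 4: freezing the scale.}
Extend the system by coordinates $0\le u_l<K_l$, where
$K_l=m^{6C_1}N_0^{d_l}$, letting $T_l$ add $1$ to $u_l$ modulo $K_l$. Put
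$x_l=T_l^{-u_l}x$. Define $g_l^{a,t}=w(t,u_l)$, where $w$ is the $a$-th
element of the net $\mathcal N_\eps(x_l)$ for the index $l$. If $V(x_l)>m^3$
or there is no such element, put $g_l^{a,t}=0$.

Outside a set of measure $O(m^{-5})$ we have $V(x_l)\le m^3$ for all $l$, and
no $u_l+p_l(h)$ with $h\le N_0$ leaves $[0,K_l)$. There, Step 1 and
H\"older's inequality give
$$
\sup_j|A_{N_j}(F_{1,j},\ldots,F_{k,j})|\le\sum_{a_1,\ldots,a_k}\int_0^1
|A_{N_0}(g_1^{a_1,t},\ldots,g_k^{a_k,t})|\,dt+\mathcal R,
$$
with $\|\mathcal R\|_1\lesssim m^{O(1)}\eps^{(\gamma-r)/kq}+\Theta^{-1}$ by
\eqref{E:chain}. Choose $\eps=m^{-O(1)}$ so that
$\|\mathcal R\|_1\lesssim m^{-5}$. The sum then has $m^{O(1)}$ terms, and
$\|g_l^{a,t}\|_P\lesssim m$ by \eqref{E:two} and the large sieve.

Take $l=l_0$, $g=g_l^{a,t}$, $Q=(m-1)^{C_1}$ and
$H=\lfloor N_0^d/10Q^2\rfloor$. The spectral theorem gives
$$
\nu_g(\fM_l(N_0,Q))\lesssim\sum_{b\le Q}\|\bbE_{h\le H}\,g\circ T^{bh}\|_2^2 .
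$$
All frequencies of $w$ have denominator greater than $Q$. So the inner
average is $O(\Theta^3/H)$ when $u_l<K_l-N_0^d$. The remaining points have
measure $m^{-6C_1}$ and contribute $O(m^{2-3C_1})$ to each squared norm.
Lemma~\ref{L:forms}(i) now shows that each term of the sum has $L^1$ norm
$O(m^{k-cC_1})$. Choosing $C_1$ large and using Markov's inequality proves
(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:red1}]
Let $m=m(j)$. By the Ionescu--Wainger theorem and transference,
$\sum_{\theta\in\Sigma_m}\Pi^{m,j}_\theta f_l$ has $L^P$ norm $O(m)$. Its
difference from $f_l$ has no spectrum in $\fM_l(N_j,2^{m-1})$. So
Lemma~\ref{L:forms}(i) gives
$\|A_{N_j}-B_j(m,m)\|_1\lesssim m^k2^{-cm}$, which is summable in $j$. Use
Lemma~\ref{L:sup} to pass from $B_j(m,m)$ to $B_j(s(m),m)$, and then to lower
$m$ one unit at a time. By the Borel--Cantelli lemma, for almost every $x$
and all sufficiently large $m_0$,
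$$
\limsup_{j\to\infty}|A_{N_j}(x)-B_j(s(m_0),m_0)(x)|\lesssim1/m_0 .
$$
For fixed $m_0$ and rational $\theta$, Birkhoff's theorem shows that
$\Pi^{m_0,j}_\theta f_l$ converges boundedly almost everywhere to a
$T_l$-periodic function. By Bourgain's maximal inequality we may replace it
by this limit, and averages of periodic functions converge. Thus $A_{N_j}$
converges almost everywhere. Taking $\lambda=2^{1/i}$ for all $i$ gives
convergence of $A_N$, because the functions are bounded.

If $f_l$ is orthogonal to the rational Kronecker factor of $T_l$, then
$\nu_{f_l}(\fM_l(N,Q))\to0$ for every fixed $Q$. The limit is then $0$ by
Theorem~\ref{T:inverse}.
\end{proof}

\section{Reduction to a relative inverse theorem}\label{S:relative}

From now on all functions are bounded by $1$, and $0<\delta\le1/2$. A bound
$O(1)$ depends only on the polynomials, the step, and the bounds $O(1)$ in
the hypotheses.

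An \emph{error family} $\fE$ on a probability space is a set of functions
that contains the constants and is closed under complex conjugation. An
\emph{error} is an average of products of $O(1)$ members of $\fE$. We write
$$
f\sim\fE\quad\text{if}\quad\Bigl|\int fE\Bigr|\ge\delta^{O(1)}
\text{ for some error }E .
$$
When a group acts, we require $\fE$ to be invariant. A property holds for
\emph{many} values of a random parameter if its probability is at least
$\delta^{O(1)}$. An integer parameter of \emph{weight} $w$ is uniformly
distributed over $|t|\le\delta^{-O(1)}N^w$. The variable $n$ has weight $1$,
and exponents of $T_l$ have weight $d_l$. We put $\Delta_gf=f^g\ol f$.

\begin{lemma}\label{L:CS}
If $cF_a\sim\fE$ for many $a$, then $F_a\ol{F_{a'}}\sim\fE$ for many pairs
$(a,a')$.
\end{lemma}

\begin{proof}
Choose errors $E_a$ with $\bbE_a\int cF_aE_a\ge\delta^{O(1)}$. Then
$\|\bbE_aF_aE_a\|_2^2\ge\delta^{O(1)}$, and we expand the square.
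\end{proof}

In particular, if $\Delta_{g^t}F\sim\fE$ for many $t$, we may \emph{shrink}
the range of $t$ by any factor $\delta^{O(1)}$: apply the lemma on a short
interval that contains many such $t$.

\begin{theorem}\label{T:rel}
Let $\fE$ be an error family on a nilpotent system. Suppose that
\begin{equation}\label{E:hyp}
f_0\prod_{i=1}^kf_i\circ T_i^{p_i(n)}\sim\fE\quad\text{for many }n .
\end{equation}
Then for every $l\ge1$ we have $\Delta_{T_l^m}f_l\sim\fE$ for many $m$.
\end{theorem}

Eigenfunctions satisfy the conclusion whatever their eigenvalue. This is
unavoidable, since the error in \eqref{E:hyp} may depend on $n$.

Put $p_0=0$ and $T_0=\mathrm{id}$. Given \eqref{E:hyp} and $j\ge1$, let
$\Phi_n=\prod_{i\ne j}f_i\circ T_i^{p_i(n)}$. Choose errors $E_n$ that make
the integrals in \eqref{E:hyp} positive and large for many $n$, and put
$E_n=0$ for the other $n$. The \emph{dual function} in place $j$ is
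$$
\sigma=\bbE_n(\Phi_nE_n)\circ T_j^{-p_j(n)} .
$$
Since $\int f_j\sigma\ge\delta^{O(1)}$, it has two properties.

(D1) The hypothesis \eqref{E:hyp} holds with $\ol\sigma$ in place of $f_j$.

(D2) If $\sigma F_a\sim\fF$ for many $a$, where $\fF\supset\fE$ is an error
family, then $\Phi_n\cdot F_a\circ T_j^{p_j(n)}\sim\fF$ for many $(n,a)$.

\begin{proposition}\label{P:red2}
Theorem~\ref{T:inverse} follows from Theorem~\ref{T:rel}.
\end{proposition}

\begin{proof}
If $N\le\delta^{-O(1)}$, the major arcs cover $\bbT$ and there is nothing to
prove. Otherwise let $\fE$ consist of the constants, let $j\ne l$, and form
$\sigma$ with $E_n=1$, averaging over $1\le n\le N$. By (D1) and
Theorem~\ref{T:rel},
$\bbE_{|m|\le N^{d_j}}|\widehat{\nu_\sigma}(m)|^2\ge\delta^{O(1)}$. Put
$K(\xi)=|\bbE_{m\le2N^{d_j}}e(m\xi)|^2$. Then
$\iint K(\xi-\theta)\,d\nu_\sigma(\xi)\,d\nu_\sigma(\theta)\ge\delta^{O(1)}$.
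So for some $\theta$ the operator
$U\sigma=\bbE_{m\le2N^{d_j}}e(-m\theta)\sigma\circ T_j^m$ satisfies
$\|U\sigma\|_2\ge\delta^{O(1)}$. We may therefore replace $f_j$ by
$g_j=\ol{U^*U\sigma}$ and keep the integral at least $\delta^{O(1)}$. With
$\theta_j=-\theta$,
$$
\|g_j\circ T_j^u-e(u\theta_j)g_j\|_\infty\lesssim|u|N^{-d_j}.
$$

Do this for each $j\ne l$ in turn, and split $[1,N]$ into intervals of length
about $\delta^{C'}N$, with $C'$ large. On one of them, $I$, we obtain
$$
\Bigl\|\bbE_{n\in I}\,e\Bigl(\sum_{j\ne l}\theta_jp_j(n)\Bigr)
f_l\circ T_l^{p_l(n)}\Bigr\|_2\ge\delta^{O(1)} .
$$
The spectral theorem and Weyl's theorem finish the proof.
\end{proof}

\section{Reduction to a Gowers norm in a central direction}\label{S:central}

Consider the free nilpotent Lie algebra of the given step on
$X_1,\ldots,X_k$, and give $X_i$ weight $d_i$. Order a Hall basis by the
length of the brackets, and brackets of equal length by weight. Divide each
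bracket of length $\ell$ by $c_0^{\ell-1}$, with $c_0$ a sufficiently
divisible integer. The integer span of the resulting basis
$Y_1,\ldots,Y_{D_0}$ then exponentiates to a group. Put $Z_a=\exp Y_a$, and
$T_i=Z_i$ for $i\le k$.

For $k\le D\le D_0$, let $G_D$ be the quotient by $Z_{D+1},\ldots,Z_{D_0}$.
We identify it with $\bbZ^D$, giving the coordinate $\gamma_a$ the weight
$w_a$ of $Y_a$. The group law is polynomial and homogeneous for these
weights, so substitutions such as $\gamma\mapsto T_i^{p_i(n)}\gamma$ preserve
the meaning of ``many''. The element $Z_D$ is central in $G_D$, and
$G_k=\bbZ^k$. We prove Theorem~\ref{T:rel} in the following form, in which no
group acts on the errors.

\begin{theorem}\label{T:model}
Let $\fE$ be an error family on a probability space $\Omega$, and let
$f_0,\ldots,f_k$ map $G=G_D$ to functions on $\Omega$. Suppose that
\begin{equation}\label{E:hyp2}
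\prod_{i=0}^kf_i(T_i^{p_i(n)}\gamma)\sim\fE\quad\text{for many }(\gamma,n).
\end{equation}
Then for every $l\ge1$ we have $\Delta_{T_l^m}f_l(\gamma)\sim\fE$ for many
$(\gamma,m)$.
\end{theorem}

This implies Theorem~\ref{T:rel}. Indeed, the $T_i$ generate a free nilpotent
subgroup of finite index in $G_{D_0}$, which acts on $X$. We take
$f_i(\gamma)=f_i\circ\gamma$ on this subgroup and $f_i(\gamma)=0$ elsewhere.

Conversely, we can \emph{fold} \eqref{E:hyp2} into a system. Cut off the
functions to a box that contains the points in \eqref{E:hyp2}. The elements
with $K^{w_a}\mid\gamma_a$ for all $a$ form a subgroup $\Lambda$ of index
$\prod K^{w_a}$. For a suitable $K=\delta^{-O(1)}N$, a larger box injects
into $G/\Lambda$. The $f_i$ become functions on $X=G/\Lambda\times\Omega$,
and they satisfy \eqref{E:hyp} for the family of functions that are errors on
each copy of $\Omega$. A conclusion about commuting differences of $f_l$ on
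$X$ unfolds to $G$ after we shrink the ranges.

We argue by induction on $k$. So we assume Theorem~\ref{T:rel} for $k-1$
terms and hence, by folding, Theorem~\ref{T:model} with any one of
$f_1,\ldots,f_k$ omitted. The next estimate is proved in
Section~\ref{S:gowers}.

\begin{proposition}\label{P:gowers}
Let $k\ge2$ and assume \eqref{E:hyp2}. If $D>k$, let $a=D$. If $D=k$, let
$a\le k$ and assume that $f_a$ is invariant under $T_{a+1},\ldots,T_k$. Put
$Z=Z_a$. Then for every $l\in\{1,\ldots,k\}\setminus\{a\}$ there is $r=O(1)$
such that
\begin{equation}\label{E:gowers}
\Delta_{Z^{h_1}}\cdots\Delta_{Z^{h_r}}\Delta_{T_l^m}f_l(\gamma)\sim\fE
\quad\text{for many }(\gamma,m,h).
\end{equation}
\end{proposition}

\begin{proposition}\label{P:red3}
Theorem~\ref{T:model} follows from Proposition~\ref{P:gowers}.
\end{proposition}

\begin{proof}
List the conditions ``$f_l$ is invariant under $Z_a$'', for $1\le l\le k$ and
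$a\ne l$, in order of decreasing $a$. We show by backward induction that the
theorem holds for functions satisfying any initial segment of the list. If
$f_1,\ldots,f_k$ are invariant under $Z_a$ for all $a>D$, we fix the
remaining coordinates in $f_0$ and work on $G_D$.

\smallskip\noindent\emph{Step 1: all the conditions hold.}
This includes the case $k=1$. Here $G=\bbZ^k$ and $f_l$ depends only on
$\gamma_l$. Put $F(\gamma)=\prod_{l\ge1}f_l(\gamma_l)$ and
$p=(p_1,\ldots,p_k)$. By Lemma~\ref{L:CS},
$F(\gamma+v)\ol{F(\gamma)}\sim\fE$ for many $(\gamma,v)$, where
$v=p(n)-p(n')$. Each further use of the lemma replaces $v$ by the difference
of two independent copies. After $O(1)$ uses, \eqref{E:moment} shows that the
law of $v$ is $O(N^{-d_1-\cdots-d_k})$ at every point. Thus
$F(\gamma')\ol{F(\gamma)}\sim\fE$ for many $(\gamma,\gamma')$. Fix all
variables except $\gamma'_l$ and use Lemma~\ref{L:CS} once more.

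\smallskip\noindent\emph{Step 2: lowering the degree.}
Suppose that the theorem is known when one more condition holds, namely
invariance of $f_l$ under $Z=Z_a$. We work on $G_D$ with $D=\max(a,k)$, where
$Z$ is central. Let $H_j$ be the central subgroup under which $f_j$ is
currently assumed invariant.

Dual functions can be formed here too. Put
$\Phi(\gamma,n)=\prod_{i\ne j}f_i(T_i^{p_i(n)}\gamma)$ and choose errors
$E_{\gamma,n}$ as before. Let $\sigma(y)$ be the sum of
$\Phi(\gamma,n)E_{\gamma,n}$ over the pairs with
$T_j^{p_j(n)}\gamma\in H_jy$, divided by the largest possible number of
terms. Then $\sigma$ is $H_j$-invariant, (D1) holds, and (D2) holds for
$H_j$-invariant functions $F_a$.

Take $j=l$, and write $T=T_l$, $p=p_l$. By (D1) and
Proposition~\ref{P:gowers}, $\sigma$ satisfies \eqref{E:gowers}. We claim
that if $r\ge1$, it also satisfies \eqref{E:gowers} with $r-1$ in place of
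$r$. Apply (D2) to the factor $\sigma(y)$, and write $m$ for $m+p(n)$. With
$\mathcal C$ denoting conjugation and $\omega\in\{0,1\}^r$, we get, for many
$(\gamma,n,m,h)$,
$$
\Phi(\gamma,n)\prod_{\omega\ne0}\mathcal C^{|\omega|}
\sigma(Z^{\omega\cdot h}T^{p(n)}\gamma)
\prod_\omega\mathcal C^{|\omega|+1}\sigma(Z^{\omega\cdot h}T^m\gamma)\sim\fE .
$$
After the substitution $\gamma\mapsto Z^{-h_1}\gamma$, the factors with
$\omega_1=1$ do not depend on $h_1$. Lemma~\ref{L:CS} removes them and
differences all other factors along $Z$. Repeat this for
$h_2,\ldots,h_{r-1}$. Let a prime denote the application of
$\Delta_{Z^{h_1}}\cdots\Delta_{Z^{h_{r-1}}}$, and put $t=h_r$. Then for many
values of the variables,
$$
\prod_{i\ne l}f_i'(T_i^{p_i(n)}\gamma)\cdot
\ol{\sigma'(Z^tT^{p(n)}\gamma)}\cdot
\ol{\sigma'(T^m\gamma)}\,\sigma'(Z^tT^m\gamma)\sim\fE .
$$

Let $z(\gamma)$ be the $a$-th coordinate of $T^{-\gamma_l}\gamma$. It is
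invariant under $T$ and $H_l$, and $z(Z\gamma)=z(\gamma)+1$. Substitute
$t=t_0-z(\gamma)$, and fix $t_0,m,h_1,\ldots,h_{r-1}$. The last two factors
can be absorbed in $f_0'$. The function in place $l$ is now the conjugate of
$y\mapsto\sigma'(Z^{t_0-z(y)}y)$, which is invariant under both $H_l$ and
$Z$. By the induction hypothesis,
$\Delta_{T^m}\sigma'(Z^{t_0-z(y)}y)\sim\fE$ for many $(y,m)$. This holds for
many $(t_0,h_1,\ldots,h_{r-1})$, which proves the claim.

\smallskip\noindent\emph{Step 3: conclusion.}
By Step 2, $\Delta_{T^m}\sigma(y)\sim\fE$ for many $(y,m)$. By (D2),
$\Phi(\gamma,n)\ol{\sigma(T^{m+p(n)}\gamma)}\sim\fE$ for many
$(\gamma,n,m)$. Fix $m+p(n)$ and absorb the last factor in $f_0$. The theorem
for $k-1$ terms gives the conclusion for every $f_j$ with $j\ne l$. To get it
for $f_l$, apply what we just proved to the dual function in some place
$j\ne l$. Then remove that place in the same way, and use the theorem for
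$k-1$ terms again.
\end{proof}

\section{Joining two periodicities}\label{S:join}

Let $G=G_D$ act on $X$, and put $Y=X\times\bbZ^2$. Let $\bG$ be the group of
transformations
$$
(y,\bn)\mapsto(\phi(\bn)y,\bn+\mathbf c),\qquad\bn=(n,n'),
$$
where $\phi\colon\bbZ^2\to G$ is polynomial, its coordinates for brackets of
length $\ell$ have degree at most $\ell d_k$, and its $i$-th coordinate has
degree less than $d_i$ for $i\le k$. This group is nilpotent of step $O(1)$.
To see this, give the shifts grade $1$, and give a monomial of degree $e$
times a bracket of length $\ell$ the grade $\ell(d_k+1)-e$. We call
$\mathbf c$ the \emph{displacement}, and we call the transformation
\emph{vertical} if $\mathbf c=0$.

On $Y$, the integral in the definition of $\sim$ means
$N^{-2}\sum_{|\bn|\le O(N)}\int_X$, and error families contain the bounded
functions of $\bn$. So $\sim$ is preserved by translations of displacement
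$O(N)$, and Lemma~\ref{L:CS} remains valid.

The following definitions apply to $G$ acting on $X$ and to $\bG$ acting on
$Y$. Let $\bu$ be a tuple of $O(1)$ group elements. A function is
\emph{$(\bu,L)$-smooth over $\fF$} if it has the form
$$
\beta=\bbE_{\kappa\sim\nu}\,c^\kappa E_\kappa ,
$$
where the $E_\kappa$ are errors and $\nu$ is a finitely supported probability
measure with $\|\nu g-\nu\|_1\le1/L$ for all words $g$ of length at most $L$
in $\bu$. We call $c$ the \emph{core}. A function invariant under $\bu$ is
$(\bu,L)$-smooth for every $L$. If $\beta$ is $(\bu,L)$-smooth, then
$\beta^g$ is $(\bu^g,L)$-smooth, where $\bu^g=g^{-1}\bu g$.

Let $\cA$ be a conjugation invariant family of tuples of a fixed length. We
write $\fF[\cA,L]$ for the error family obtained from $\fF$ in $O(1)$ rounds.
In each round we adjoin all functions that are $(\bu,L)$-smooth, for some
$\bu\in\cA$, over the family obtained so far.

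\begin{proposition}\label{P:join}
Let $\cA,\cB,\cT$ be conjugation invariant families of tuples in $\bG$. Assume
that the entries of tuples in $\cA$ and $\cB$ have displacement at most $M$,
and that those of tuples in $\cT$ are vertical. Let $b$ be a product of
$O(1)$ functions on $Y$, each invariant under some tuple in $\cB$. There is
$C=O(1)$ for which the following holds whenever $L\ge\delta^{-C}$ and
$M\le N/L^C$.

Suppose that for all $\bu\in\cA$, $\bw\in\cB$ and $1\le q\le L^C$, some tuple
in $\cT$ consists of words of length $O(1)$ in the $q$-th powers of the
entries of $\bu$ and $\bw$. Then
$$
b\sim\fF[\cA,L^C]\quad\Longrightarrow\quad b\sim\fF[\cT,L].
$$
The implied constants do not depend on $L$. The conclusion uses only measures
carried by vertical elements, and only cores that are products of translates
of $b$ and $\ol b$.
\end{proposition}

For the rest of the section, $\fF[\cT,L]$ is formed with these two
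restrictions. We begin with three lemmas.

\begin{lemma}\label{L:remove}
Let $\beta_1,\ldots,\beta_r$ be $(\bu,L)$-smooth over $\fF$, where $r=O(1)$
and $L$ exceeds a large power of $1/\delta$. Let the $g_a$ be words of length
at most $L$ in $\bu$, of displacement $O(N)$. If
$\beta_1\cdots\beta_rF_a\sim\fF$ for many $a$, then
$F_a^{g_a}\,\ol{F_{a'}^{g_{a'}}}\sim\fF$ for many $(a,a')$.
\end{lemma}

\begin{proof}
Expanding the $\beta_i$ and translating by $g_a$ gives
$F_a^{g_a}\prod_ic_i^{\kappa_ig_a}\sim\fF$ for many $(a,\kappa)$. Replacing
each $\kappa_ig_a$ by $\kappa_i$ changes the probability by at most $r/L$.
Fix the $\kappa_i$ and apply Lemma~\ref{L:CS}.
\end{proof}

The next lemma is a form of Bergelson's PET induction \cite{Ber0}. Consider a
finite list of tuples of equal length in a nilpotent group. In a \emph{move},
we select a tuple $\bu$ on the list, and an opponent selects two words
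$W_1,W_2$. All copies of $\bu$ are deleted, and every other tuple $\bu'$ is
replaced by its two conjugates by $W_i(\bu')^{-1}W_i(\bu)$, $i=1,2$. For
tuples of length one, this is just conjugation by $W_i(\bu)$.

\begin{lemma}\label{L:game}
We can empty the list in a number of moves bounded in terms of its size and
the step of the group.
\end{lemma}

\begin{proof}
Let $(K_a)_{a\ge1}$ be the lower central series. If $\bu\equiv\bu'$ modulo
$K_a$, then the descendants of $\bu'$ are congruent to $\bu'$ modulo
$K_{a+1}$. We show by downward induction on $a$ that a sublist whose members
are congruent modulo $K_a$ can be eliminated, together with its descendants,
by selecting only these tuples. If $K_a$ is trivial, one move suffices.
Otherwise, split the sublist into classes modulo $K_{a+1}$ and eliminate them
one at a time. Meanwhile the descendants of each class stay in that class,
and each move at most doubles the list. The case $a=1$ is the lemma.
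\end{proof}

Let $H$ be a subgroup of a nilpotent group with $O(1)$ generators. A
probability measure $\nu$ on $H$ is \emph{$P$-invariant} if
$\|g\nu g'-\nu\|_1\le2/P$ whenever $g,g'$ have word length at most $P$, $g$
normalizes $H$, and $gg'\in H$.

\begin{lemma}\label{L:measure}
For $P\ge2$ there is a $P$-invariant measure on $H$, carried by words of
length $P^{O(1)}$, such that the law of $\kappa\kappa'^{-1}$ for two
independent samples is also $P$-invariant.
\end{lemma}

\begin{proof}
Let $B_R$ be the ball of radius $R$. By polynomial growth, some
$R\le P^{O(1)}$ satisfies $|H\cap B_{R+2P}|\le(1+1/2P)|H\cap B_R|$. The
uniform measure on $H\cap B_R$ then has the required property with $1/P$ in
place of $2/P$. For the last assertion, note that
$g\kappa\kappa'^{-1}g'=(g\kappa g^{-1})(g'^{-1}\kappa'g^{-1})^{-1}$.
\end{proof}

Let $\Gamma$ be a free nilpotent group, of the same step as $\bG$, whose
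$O(1)$ generators are divided into tuples $\bu,\bw_1,\bw_2,\ldots$. Let it
act through a homomorphism to $\bG$ that sends $\bu$ into $\cA$ and each
$\bw_i$ into $\cB$. In its rational Lie algebra, fix an
$\mathrm{Ad}\,\Gamma$-invariant lattice $\cL$ such that $\exp(q\cL)$ is a
subgroup of $\Gamma$ for every $q\ge1$. For a subalgebra $\fh$, put
$H(\fh,q)=\exp(\fh\cap q\cL)$. Word length is polynomially comparable to the
size of the coordinates of the logarithm.

\begin{lemma}\label{L:key}
Keep the assumptions of Proposition~\ref{P:join} on $\cT$, $L$ and $M$, with
a large enough exponent. Let $\fh$ be a subalgebra that contains the
logarithms of the entries of $\bu$ and is spanned by logarithms of words of
length at most $L$, and let $q\le L$. Let $b$ be a product of $O(1)$
functions, each invariant under some $\bw_i^g$ with $g$ of length at most
$L$. There is $C'=O(1)$ with the following property. If $\nu$ is an
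$L^{C'}$-invariant measure on $H(\fh,q)$, carried by words of length at most
$N/M$, and $\Delta_\kappa b\sim\fF$ for many $\kappa\sim\nu$, then
$b\sim\fF[\cT,L]$.
\end{lemma}

\begin{proof}
We use induction on the codimension of $\fh$. All word lengths that we
introduce are $L^{O(1)}$, with exponents independent of $C'$, and $C'$ is
chosen last. The powers of $\delta$ that are lost never depend on $L$. Write
$H=H(\fh,q)$.

Suppose first that $\fh$ contains the logarithms of all entries of one of the
tuples $\bw_i^g$. Then $H$ contains the $q'$-th powers of these entries and
of those of $\bu$, for some $q'=O(q)$. So it contains a tuple $\mathbf t$
that maps into $\cT$. Let $\nu'$ be a $2L$-invariant measure on the group
generated by $\mathbf t$, with respect to these generators, as in
Lemma~\ref{L:measure}. Right multiplication by $\kappa'\sim\nu'$ almost
preserves $\nu$. So for some $\kappa$ we have
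$b^{\kappa\kappa'}\ol b\sim\fF$ for many $\kappa'$. Thus $\ol b$ correlates
with a $(\mathbf t,L)$-smooth function with core $b^\kappa$, as required.

Otherwise, each factor of $b$ is invariant under an element whose logarithm
is not in $\fh$. A \emph{list} will mean $O(1)$ functions $\chi$, each
$(u,L^{C'-O(1)})$-smooth over $\fF$ for a single word $u$ of length
$L^{O(1)}$ with $\log u\notin\fh$. We call $\log u$ the \emph{direction} of
$\chi$. A function $b'$ is \emph{linked} to the list if
$(b')^\kappa\prod\chi\sim\fF$ for many $\kappa\sim\nu$. By hypothesis, $b$ is
linked to the list of the conjugates of its factors.

\smallskip\noindent\emph{Step 1: we may assume that all directions normalize
$\fh$.}
Put $\fn_0=\fh$, and let $\fn_{a+1}$ be the normalizer of $\fn_a$. This chain
reaches the whole algebra. Suppose that all directions lie in $\fn_a$, where
$a\ge2$. We eliminate those outside $\fn_{a-1}$ by the strategy of
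Lemma~\ref{L:game}. Let $u$ be selected. Since $b$ is linked, there is
$\beta=\bbE_{\kappa\sim\nu}b^\kappa E_\kappa$ with $\beta\prod\chi\sim\fF$.
By Lemma~\ref{L:remove}, for at least $\delta^{O(1)}L$ values of $|t|\le L$,
$$
\beta\;\ol{\beta^{u^t}}\prod\chi\,\ol{\chi^{u^t}}\sim\fF ,
$$
where the product is over the functions with direction other than $\log u$.

Conjugation by $u^t$ preserves $\fn_a$ and $\fn_{a-1}$. It moves a given
direction into $\fh$ for only $O(1)$ values of $t$, because this is a
polynomial condition that fails at $t=0$. Choose $t\ne0$ avoiding these
values. Since $\log u\notin\fn_1$, the conjugate of $\fh$ by $u^t$ differs
from $\fh$, and it lies in $\fn_{a-1}$. So $\beta^{u^t}$ is smooth with some
direction in $\fn_{a-1}\setminus\fh$, and we add its conjugate to the list.
Expanding $\beta$ shows that $b$ is linked to the new list. After $O(1)$
moves all directions lie in $\fn_{a-1}$, and we continue down to $\fn_1$.

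\smallskip\noindent\emph{Step 2: enlarging $\fh$.}
Let $b'$ be a product of $O(1)$ translates of $b$ and $\ol b$ by words of
length $L^{O(1)}$. Suppose that $b'$ is linked to a list with directions in
$\fn_1\setminus\fh$. We show that $b'\sim\fF[\cT,L]$, by induction on the
number of moves left in the strategy of Lemma~\ref{L:game}. If the list is
empty, then $b'\sim\fF$.

Otherwise let $u$ be selected, and put $\fh'=\fh+\bbQ\log u$. For a suitable
$q'\le L^{O(1)}$, every $g\in H(\fh',q')$ has the form $hu^t$ with $h\in H$
and $t\in\bbZ$. Indeed, $t$ and $\log h$ are polynomials in $\log g$ without
constant term, whose coefficients have numerators and denominators
$L^{O(1)}$. Take the measure of Lemma~\ref{L:measure} on $H(\fh',q')$, with
$P=L^{O(1)}$ large enough for the present lemma to apply to $\fh'$, $q'$ and
$b'$. Let $g=hu^t$ and $g'=h'u^{t'}$ be independent samples from it.

Since $u$ normalizes $H$, the map $\kappa\mapsto g\kappa u^{-t}$ almost
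preserves $\nu$. Hence $(b')^{g\kappa u^{-t}}\prod\chi\sim\fF$ for many
$(\kappa,g)$. For fixed $\kappa$, apply Lemma~\ref{L:remove} with the shifts
$u^t$. We get
$$
\Bigl((b')^g\,\ol{(b')^{g'}}\Bigr)^\kappa\prod\chi^{u^t}\,
\ol{\chi^{u^{t'}}}\sim\fF\quad\text{for many }(\kappa,g,g'),
$$
where the functions with direction $\log u$ have been removed. The new
directions are still in $\fn_1\setminus\fh$. By the induction on moves,
$(b')^g\ol{(b')^{g'}}\sim\fF[\cT,L]$ for many $(g,g')$. Thus
$\Delta_{gg'^{-1}}b'\sim\fF[\cT,L]$ for many $(g,g')$. The lemma for $\fh'$,
with $\fF[\cT,L]$ in place of $\fF$, gives $b'\sim\fF[\cT,L]$. Taking $b'=b$
finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:join}]
We use induction on the number of rounds in $\fF[\cA,L^C]$. Let $\fF'$ be the
family before the last round. Then $b\prod\beta\sim\fF'$ for $O(1)$ functions
$\beta$ that are smooth over $\fF'$ along tuples in $\cA$. Apply the strategy
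of Lemma~\ref{L:game} to these tuples, and use a second induction on the
number of moves left. If no $\beta$ remains, the first induction applies.

Otherwise let $\bu$ be selected. Form $\Gamma$ from $\bu$ and the tuples under
which the factors of $b$ are invariant. Let $\fh$ be the subalgebra generated
by the logarithms of the entries of $\bu$. Take the measure of
Lemma~\ref{L:measure} on $H(\fh,1)$, with $P=L^{O(1)}$ large enough for
Lemma~\ref{L:key}. The subgroup generated by $\bu$ is a retract of $\Gamma$
and contains $H(\fh,1)$. So the samples are words $g=W(\bu)$ of length
$L^{O(1)}$. By Lemma~\ref{L:remove},
$$
b^g\,\ol{b^{g'}}\prod\beta^g\,\ol{\beta^{g'}}\sim\fF'
\quad\text{for many }(g,g'),
$$
where the functions attached to $\bu$ have been removed.

If $\beta$ is smooth along $\bu'$, then $\beta^g$ is smooth along $(\bu')^g$.
It is therefore also smooth along the conjugate of $\bu'$ by
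$W(\bu')^{-1}W(\bu)$, whose entries are words of length $L^{O(1)}$ in
$(\bu')^g$. This costs a factor $L^{O(1)}$ in the smoothness parameter, which
is harmless for large $C$. So we have made a move, and the second induction
gives $b^g\ol{b^{g'}}\sim\fF[\cT,L]$ for many $(g,g')$. Now apply
Lemma~\ref{L:key} to the law of $gg'^{-1}$, with $\fF[\cT,L]$ in place of
$\fF$.
\end{proof}

\section{The Gowers norm estimate}\label{S:gowers}

It remains to prove Proposition~\ref{P:gowers}. We fold, and so work with
\eqref{E:hyp} on $X=G/\Lambda\times\Omega$. When $D=k$ we cut off $f_a$ only
in its first $a$ coordinates, which preserves its invariance. Enlarging $N$,
we may assume that $|n|\le N$. If $N\le\delta^{-O(1)}$, then \eqref{E:gowers}
holds with $r=0$ because of the single value $m=0$. So we may assume that $N$
exceeds any given power of $1/\delta$.

Let $w$ be the weight of $Z$. We first treat one exponent of $Z$ at a time.
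The parameters $L$ and $R$ below are powers of $1/\delta$, with $L$ large and
$R$ a large power of $L$. Put $M=\lfloor N/R\rfloor$.

\begin{lemma}\label{L:chain}
Let $0<v<M^w$, and let $\cZ$ consist of the elements $Z^{qv}$ with
$0<q\le R$. Then $\Delta_{T_l^m}f_l\sim\fE[\cZ,L]$ for many $m$. The implied
constants do not depend on $v$, $L$ or $R$.
\end{lemma}

\begin{proof}
Let $\cD$ be the list formed by $1$, $M$ and the $w$ digits of $v$ in base
$M$. Then
\begin{equation}\label{E:digits}
v\text{ is a sum of }w\text{ products, each of }w\text{ members of }\cD .
\end{equation}
For $J\subset\{1,\ldots,k\}$, let $\cU_J$ be the family of tuples
$(u_{j,\mu})$ in $G$, indexed by $j\in J$ and $\mu\in\cD^{d_j}$, such that
the first $j$ coordinates of $u_{j,\mu}$ are
$$
(0,\ldots,0,\;q_j\mu_1\cdots\mu_{d_j}).
$$
Here $q_j$ is independent of $\mu$ and $0<|q_j|\le Q_J$, where the bounds
$Q_J=L^{O(1)}$ are chosen below. Let $\cT_J$ be the family of tuples of
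vertical elements of $\bG$ whose value on every fiber lies in $\cU_J$. Both
families are conjugation invariant.

Let $\fF$ be the family of functions on $Y$ that are errors for $\fE$ on
every fiber. Evaluation on a fiber is a homomorphism on vertical elements.
Hence the conclusion $b\sim\fF[\cT_J,L]$ of Proposition~\ref{P:join} implies
that $b(\cdot,\bn)\sim\fE[\cU_J,L]$ for many $\bn$.

Fix $j\ge1$. For $0\le i\le k$ with $i\ne j$, put
$g_i(n)=T_i^{p_i(n)}T_j^{-p_j(n)}$. Let $\partial^m$ shift $n$ by $m$, and
let
$$
S_i^m(y,n,n')=\bigl(g_i(n+m)^{-1}g_i(n)y,\;n+m,\;n'\bigr).
$$
Then $S_i^m\in\bG$ preserves the function $f_i(g_i(n)y)$. Define
$\partial'^m$ and $S_i'^m$ in the same way using $n'$.

\smallskip\noindent\emph{Step 1: commutators.}
Let $(\alpha_m)_{m\in\cD}$ be a conjugate of $(S_i^m)_{m\in\cD}$, and let
$(\tau_m)_{m\in\cD}$ be a conjugate of $(\partial^m)_{m\in\cD}$. Conjugation
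in $\bG$ changes neither the displacement nor the part of degree $d_j-1$ of
the $j$-th coordinate. So $\alpha_{\mu_1}^q\tau_{\mu_1}^{-q}$ is vertical,
and this part of its $j$-th coordinate is $q\mu_1d_ja_jn^{d_j-1}$, where
$a_j$ is the leading coefficient of $p_j$. Taking a commutator with
$\tau_m^q$ differences the first $k$ coordinates in $n$, with step $\pm qm$.
Do this for $m=\mu_2,\ldots,\mu_{d_j}$. The coordinates before the $j$-th
vanish, since the degrees are distinct, and the $j$-th becomes
$\pm d_j!\,a_jq^{d_j}\mu_1\cdots\mu_{d_j}$. Thus words of length $O(1)$ in
the $\alpha_m^q$ and $\tau_m^q$ form a tuple in $\cT_{\{j\}}$, provided that
the bound on $q_j$ is large enough. The same holds with $n'$ in place of $n$.

\smallskip\noindent\emph{Step 2: the case $D=k$.}
Take $j=a$. Let $\sigma$ be the dual function in place $a$, averaged over the
finite group through which $T_{a+1},\ldots,T_k$ act. Since $f_a$ is invariant
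under this group, (D1) holds. So $b(y,\bn)=\ol{\sigma(y)}$ satisfies
$b\prod_{i\ne a}f_i(g_i(n)y)\sim\fF$. Apply Proposition~\ref{P:join}, with
$\cA$ the conjugates of the tuples $(S_i^m)_{m\in\cD}$ and $\cB$ the
conjugates of $(\partial^m)_{m\in\cD}$. By Step 1,
$\sigma\sim\fE[\cU_{\{a\}},L^2]$.

All cores here are invariant under $T_{a+1},\ldots,T_k$. We may therefore set
the last $k-a$ coordinates to zero in all measures and tuples. By
\eqref{E:digits}, $Z^{q_av}$ is a word of length $O(1)$ in each resulting
tuple, so $\sigma\sim\fE[\cZ,L]$. Expanding $\sigma$ gives
$\Phi_n\sim\fE[\cZ,L]$ for many $n$. Theorem~\ref{T:rel} for $k-1$ terms, with
this error family, gives the lemma.

\smallskip\noindent\emph{Step 3: the case $D>k$.}
We build up $J$ one index at a time, starting with $l$. At each stage we
prove the following, for all functions satisfying \eqref{E:hyp} and every
$i\ge1$ other than the index added last:
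\begin{equation}\label{E:stage}
\Delta_{T_i^m}f_i\sim\fE[\cU_J,L_J]\quad\text{for many }m .
\end{equation}
For $J=\emptyset$ every function is smooth. So \eqref{E:stage} only says that
$\|\Delta_{T_i^m}f_i\|_1\ge\delta^{O(1)}$ for many $m$, and this follows from
$\|f_i\|_1\ge\delta^{O(1)}$ and the Cauchy--Schwarz inequality.

Assume \eqref{E:stage} for $J$, and let $J'=J\cup\{j\}$ with $j\notin J$. Let
$\sigma$ be the dual function in place $j$. By (D1), for many $m$ the
function $\sigma\cdot\ol{\sigma}\circ T_j^m$ correlates with an error $E$
from $\fE[\cU_J,L_J]$. Expand both copies of $\sigma$, and put
$$
b(y,n,n')=\prod_{i\ne j}f_i(g_i(n)y)\prod_{i\ne j}\ol{f_i(g_i(n')T_j^my)} .
$$
We obtain $bE\sim\fF$. Let $\cB$ consist of the conjugates of the tuples
$(S_i^t)_{t\in\cD}$ and $(S_i'^t)_{t\in\cD}$. Let $\cA$ consist of the
conjugates of the tuples formed by a member of $\cU_J$ together with all
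$\partial^t$ and $\partial'^t$, $t\in\cD$. The function $E$, and each smooth
function used to build it, is independent of $\bn$. So we may convolve all
the measures involved with an almost invariant measure on the shifts, which
shows that $b\sim\fF[\cA,L_J/2]$.

By Step 1, Proposition~\ref{P:join} applies with $\cT=\cT_{J'}$, provided
that $L_J$ is a large power of $L_{J'}$ and $Q_{J'}=Q_JL_{J'}^{O(1)}$. After
translating by $T_j^{p_j(n)}$, it gives
$$
\Phi_n\cdot\ol{\Phi_{n'}}\circ T_j^{\,m+p_j(n)-p_j(n')}\sim\fE[\cU_{J'},L_{J'}]
\quad\text{for many }(m,n,n').
$$
Fix $n'$ and $m+p_j(n)$, and absorb the second factor in $f_0$.
Theorem~\ref{T:rel} for $k-1$ terms now gives \eqref{E:stage} for $J'$.

The implied constants at each stage do not depend on the $L_J$. We can
therefore choose these in reverse order, starting from $L^2$ for the full
set. We then choose the $Q_J$, starting from $Q_\emptyset=1$, and finally
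$R$. Since $k\ge2$, the index $l$ is not added last. So \eqref{E:stage} holds
for $i=l$ and $J=\{1,\ldots,k\}$.

An integer multiple of $\log Z$ is a bracket in some
$X_{j_1},\ldots,X_{j_\ell}$, with $d_{j_1}+\cdots+d_{j_\ell}=w$. In $G_D$ all
longer brackets vanish, and so do all brackets of length $\ell$ and weight
greater than $w$. So the corresponding group commutator of
$u_{j_1,\mu^1},\ldots,u_{j_\ell,\mu^\ell}$ does not depend on the coordinates
that the definition of $\cU_J$ leaves free. It equals $Z^{q\mu}$, where $\mu$
is the product of all entries of $\mu^1,\ldots,\mu^\ell$ and
$q=c_0^{\ell-1}q_{j_1}\cdots q_{j_\ell}$. By \eqref{E:digits}, $Z^{|q|v}$ is a
word of length $O(1)$ in the tuple. Hence
$\fE[\cU_J,L^2]\subset\fE[\cZ,L]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gowers}]
Let $F=\Delta_{T_l^m}f_l$, and suppose that $F\sim\fE[\cZ,L]$. Take the
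smooth functions of the last round and group them by the value of $q$. Remove
one group with Lemma~\ref{L:remove}. This differences everything else along
$Z^{qtv}$, where we may take $0<t\le L$. Since $Z$ is central, no new values
of $q$ appear. Continuing through all groups and all rounds, we find $O(1)$
integers $0<c_i\le RL$ such that the iterated difference of $F$ along the
elements $Z^{c_iv}$ is $\sim\fE$.

Now fix $L$ and $R$ as powers of $1/\delta$. By Lemma~\ref{L:chain} and the
pigeonhole principle, the same integers $c_i$ work for many pairs $(v,m)$,
where $v$ has weight $w$. Expand the differences and collect equal exponents.
For many $m$ there are then functions $F_1,\ldots,F_r$, independent of $v$,
such that
$$
F\prod_{i=1}^rF_i\circ Z^{\lambda_iv}\sim\fE\quad\text{for many }v .
$$
Here the $\lambda_i\le\delta^{-O(1)}$ are fixed distinct positive integers.
Translate by $Z^{-\lambda_1v}$, apply Lemma~\ref{L:CS} to remove $F_1$, and
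translate back. For many $h$ we obtain a relation of the same form, in which
$F_1$ is absent, $F$ is replaced by $\Delta_{Z^{\lambda_1h}}F$, and the other
$F_i$ are replaced by suitable differences. After $r$ such steps,
$\Delta_{Z^{h_1}}\cdots\Delta_{Z^{h_r}}F\sim\fE$ for many $(m,h)$. Shrinking
the ranges and unfolding gives \eqref{E:gowers}.
\end{proof}

By Proposition~\ref{P:red3}, this completes the induction on $k$ and proves
Theorems~\ref{T:model} and~\ref{T:rel}. Theorem~\ref{T:inverse} follows by
Proposition~\ref{P:red2}, and Theorem~\ref{T:main} by
Proposition~\ref{P:red1}.

\end{document}
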